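\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Finite number of cracks in dimension 3]{Finite number of cracks for Mumford-Shah minimizers in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of a Mumford-Shah minimizer in dimension 3 has locally finitely many connected components, and that the singular set of a global minimizer in $\R^3$ is connected. In the plane, these statements are the core of the recently solved Mumford-Shah conjecture. We also show that the singular set is uniformly locally connected and has no local cut point. The proof uses neither a monotonicity formula nor a classification of blow-up limits.
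\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given an open set $\Omega\subset\R^N$ and $g\in L^\infty(\Omega)$, consider the energy
\begin{equation}\label{MS}
\int_{\Omega\setminus K}|\nabla u|^2\,dx+\int_{\Omega\setminus K}|u-g|^2\,dx+\HH^{N-1}(K),
\end{equation}
defined for relatively closed sets $K\subset\Omega$ and functions $u\in H^1(\Omega\setminus K)$. A pair $(u,K)$ of finite and least energy is called a Mumford-Shah minimizer, and $K$ is its singular set. Since adding a negligible set to $K$ costs nothing, all our minimizers are \emph{reduced}: $K$ is the support of $\HH^{N-1}|_K$. General references are \cite{afp,d,delF}.

Mumford and Shah \cite{ms} conjectured that for $N=2$ the set $K$ is a locally finite union of $C^1$ arcs. The difficulty lies in the word ``finite''. Indeed, A. Bonnet \cite{b} described $K$ in 1996 under the assumption that it has finitely many connected components, and he classified the blow-up limits, called global minimizers, whose singular set is connected. After the progress made in \cite{DavidBonnet,dleger}, these assumptions were removed in September 2026 by F. Deangelis \cite{dea}; see also \cite{oai}.

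Much less is known for $N\geq3$. The set $K$ is Ahlfors-regular \cite{dgcl}, and it is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension less than $N-1$ \cite{afpArt,DPF}. For $N=3$ it is also understood where it is close to a minimal cone \cite{lem}. None of this prevents infinitely many separate cracks from accumulating at a point. The planar results on the topology of $K$ rest on the monotonicity formulas of Bonnet and of David and L\'eger. C. Labourie and A. Lemenant \cite{LL}, who used the David-L\'eger theorem to bound the number of traces of $u$ in the plane, point to the lack of such a formula as one of the obstacles in higher dimensions. The substitute found in \cite{lem2} requires $K$ to lie in a cone. To our knowledge, the following question was therefore open for every $N\geq 3$.

\begin{question}\label{question}
Are the connected components of the singular set $K$ of a minimizer locally finite? Is the singular set of a global minimizer connected?
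\end{question}

We answer both parts positively in dimension 3. Our main result is quantitative.

\begin{theorem}\label{main}
There is a universal constant $C_0\geq1$ with the following property. Let $(u,K)$ be a Mumford-Shah minimizer in $\Omega\subset\R^3$, and let $x_0\in K$ and $r>0$ satisfy $B(x_0,C_0r)\subset\Omega$ and $C_0r\|g\|_\infty^2\leq1$. Then $K\cap B(x_0,r)$ lies in a single connected component of $K\cap B(x_0,C_0r)$.

In particular $K$ is locally connected, and every compact subset of $\Omega$ meets only finitely many connected components of $K$.
\end{theorem}

\begin{theorem}\label{mainglobal}
If $(u,K)$ is a global minimizer in $\R^3$, then $K$ is connected.
\end{theorem}

Our starting point is the idea of \cite{dea}. There, a compact piece of $K$ is translated in two orthogonal directions while the rest of $K$ stays fixed, and a Hodge decomposition shows that the two second variations add up to zero. One may see this as a form of Earnshaw's theorem in electrostatics. The rest of the planar proof has no counterpart in $\R^3$. Unbounded pieces of $K$, and sets $K$ which disconnect the plane, are handled by \cite{dleger}, and one returns from global to local minimizers through the list of blow-up limits and an $\varepsilon$-regularity theorem for each of them. In $\R^3$ there is no such list. Moreover the unbounded pieces cannot be avoided, because they are what one sees when blowing up between two components that almost touch.

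Here is the plan of the proof. By a blow-up, it suffices to exclude a global minimizer such that $K=K_1\cup K_2$ with $\dist(K_1,K_2)>0$. In Section~\ref{secvar} we write the sum of three second variations as a sum of squares (Proposition~\ref{identity}). It shows that $K_1$ can be translated for free, up to the cost of a cut-off, provided that $u$ is corrected by the solution $W$ of a div-curl system. If the cost of the cut-off is negligible, then $W$ satisfies overdetermined conditions on $K$, and we call the splitting \emph{neutral}. In Section~\ref{secrigid} we rule out neutral splittings for which the distance is attained. The overdetermined conditions force the region between $K_1$ and $K_2$ to be mean convex, and we conclude by an argument that goes back to T. Frankel \cite{frankel} and A. Kasue \cite{kasue}.

The main difficulty is the cut-off. For stable minimal surfaces in $\R^3$ with quadratic area growth, a logarithmic cut-off is enough. Here it is not, because each place where $K_1$ comes close to $K_2$ is a source for $W$, and there may be many such \emph{necks}, of all sizes. In Section~\ref{secnecks} we show that a cut-off around $n$ necks costs only $O(n^{2/3})$, while the field that a typical neck receives from the other ones stays bounded. A limit taken at typical necks is then neutral. The theorems are deduced in Section~\ref{secproof}.

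The same tools show that $K$ cannot be locally disconnected by removing a point.

\begin{theorem}\label{mainannulus}
There is a universal constant $C_1>2$ with the following property. Let $(u,K)$ be a Mumford-Shah minimizer in $\Omega\subset\R^3$, and let $x_0\in K$ and $r>0$ satisfy $B(x_0,C_1r)\subset\Omega$ and $C_1r\|g\|_\infty^2\leq1$. Then $K\cap\{r\leq|x-x_0|\leq2r\}$ lies in a single connected component of $K\cap\{r/C_1<|x-x_0|<C_1r\}$. For a global minimizer in $\R^3$, this holds for all $x_0\in K$ and $r>0$.
\end{theorem}

Thus the singular set of a global minimizer in $\R^3$ has at most one end, and if it is a cone, then its trace on the unit sphere is connected.

We end with what is not proved here. Our theorems concern the components of $K$, and not those of $\Omega\setminus K$ or the traces of $u$. They do not classify the global minimizers of $\R^3$, and they do not give the conjectured dimension $N-2$ for the set where $K$ is not smooth. Question~\ref{question} remains open for $N\geq4$. Proposition~\ref{identity} has an analogue in every dimension, but Proposition~\ref{alternative} and the estimates on the cut-off use $N=3$.

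\section{Global minimizers and a second variation identity}\label{secvar}

From now on $N=3$. We write $B_R=B(0,R)$ and $d_E=\dist(\cdot,E)$. The letter $C$ denotes universal constants, whereas $c',C'>0$ may depend on the configuration at hand.

Let $K\subset\R^3$ be closed, let $u\in W^{1,2}_{\rm loc}(\R^3\setminus K)$, and assume that
$$J(u,K;B)=\int_{B\setminus K}|\nabla u|^2\,dx+\HH^2(K\cap B)$$
is finite for every ball $B$. A \emph{competitor} in $B$ is a pair $(u',K')$ of the same kind, equal to $(u,K)$ outside a compact subset of $B$, and such that any two points outside $B\cup K$ which are separated by $K$ are also separated by $K'$. The pair $(u,K)$ is a \emph{global minimizer} if $J(u,K;B)\leq J(u',K';B)$ for all balls and all competitors. Again we assume that it is reduced.

We use three known facts. For (i) see \cite[Part H]{d}. For (ii) see \cite{afpArt}, and \cite[Theorem 8]{lem} for this class of competitors. For (iii) see \cite[Sections 37, 38 and 40]{d}.

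\begin{proposition}\label{known}
\begin{enumerate}
\item[(i)] If $(u,K)$ is a global minimizer, then $K$ is rectifiable, $J(u,K;B(x,r))\leq Cr^2$ for all $x\in\R^3$, and $\HH^2(K\cap B(x,r))\geq r^2/C$ for $x\in K$.
\item[(ii)] There are universal $\varepsilon_0,c_0>0$ such that the following holds for a global minimizer. If $x\in K$ and $K$ is within Hausdorff distance $\varepsilon_0r$ in $B(x,r)$ of a plane through $x$ with unit normal $e$, then $K\cap B(x,c_0r)$ is a $C^1$ surface which separates the two points $x\pm c_0re/2$ in $B(x,c_0r)$.
\item[(iii)] Let $(u_n,K_n)$ be global minimizers, or else Mumford-Shah minimizers with data $\Omega_n,g_n$. Let $x_n\in K_n$ and $r_n>0$. In the second case assume that $r_n\|g_n\|^2_\infty\to0$ and $\dist(x_n,\partial\Omega_n)/r_n\to\infty$. Then a subsequence of $\big(r_n^{-1/2}u_n(x_n+r_n\cdot),(K_n-x_n)/r_n\big)$ converges to a global minimizer. The sets converge locally in Hausdorff distance and the gradients converge in $L^2_{\rm loc}(\R^3)$.
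\end{enumerate}
\end{proposition}

Until the end of Section~\ref{secnecks}, $(u,K)$ is a global minimizer. A point of $K$ is \emph{regular} if $K$ is a $C^1$ surface near it, and $\nu$ then denotes a unit normal. By (i) and (ii), $\HH^2$-almost every point of $K$ is regular. By (i), an $s$-separated set $E\subset K$ has at most $C(R/s)^2$ points in any ball $B(a,R)$ with $R\geq s$. Hence, for such a ball,
\begin{equation}\label{volume}
|\{d_K<s\}\cap B(a,R)|\leq CsR^2,\qquad \int_{B(a,R)}\max(d_K,s)^{-3/2}\,dy\leq Cs^{-1/2}R^2,
\end{equation}
and a sum over dyadic annuli gives
\begin{equation}\label{sums}
\sum_{z\in E}\frac1{(s+|z-a|)^{3}}\leq Cs^{-3},\qquad \int_{\R^3}\frac{\max(d_K,s)^{-3/2}}{(s+|y-a|)^{3}}\,dy\leq Cs^{-3/2}.
\end{equation}

We regard $\sigma=\nabla u$ as an element of $L^2_{\rm loc}(\R^3;\R^3)$. A \emph{test pair} $(X,v)$ consists of $X\in C_c^\infty(\R^3;\R^3)$ and of a function $v\in W^{1,2}(\R^3\setminus K)$ with bounded support. For small $t$, the diffeomorphism $\Phi_t={\rm id}+tX$ yields the competitor $((u+tv)\circ\Phi_t^{-1},\Phi_t(K))$. The term of order $t$ in its energy vanishes, that is,
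\begin{equation}\label{first}
\int\sigma\cdot\nabla v\,dx=0,\qquad \int\big(|\sigma|^2\dv X-2\sigma\cdot DX\sigma\big)dx+\int_K\dv_KX\,d\HH^2=0.
\end{equation}
In particular $\dv\sigma=0$ in $\R^3$, while the distribution $\mu=\curl\sigma$ is supported in $K$. Since $u$ is harmonic outside $K$, the energy bound gives
\begin{equation}\label{gradient}
|D^j\sigma|\leq C(j)\,d_K^{-1/2-j}\qquad(j\geq0).
\end{equation}

Let $Q(X,v)$ be the coefficient of $t^2$ in the energy of the same competitor. Put $M=DX$ and $q=\nabla v-M^T\sigma$. The gradient of the new function at $\Phi_t(x)$ is $\sigma+tq-t^2M^Tq+O(t^3)|q|$, so that
\begin{equation}\label{Q}
Q(X,v)=\int\Big(|q|^2+2q\cdot\big((\tr M)\sigma-M\sigma\big)+p(M)|\sigma|^2\Big)dx+\int_Kp_K(M)\,d\HH^2.
\end{equation}
Here $p(M)$ and $p_K(M)$ are the coefficients of $t^2$ in $\det(I+tM)$ and in the Jacobian of $I+tM$ on the tangent plane to $K$. They are quadratic in $M$, with bounded coefficients. Thus $Q$ is a quadratic form on test pairs, and $Q\geq0$ by minimality. The next identity is a three-dimensional version of the computation in \cite{dea}, in which $\eta$ need not be locally constant on $K$.

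\begin{proposition}\label{identity}
For all $\eta\in C_c^\infty(\R^3)$ and $V\in C_c^\infty(\R^3;\R^3)$,
\begin{multline*}
\sum_{i=1}^3Q(\eta e_i,V_i)=\int|\dv V-\nabla\eta\cdot\sigma|^2\,dx\\+\int|\curl V-\nabla\eta\times\sigma|^2\,dx+\frac12\int_K|\nabla_K\eta|^2\,d\HH^2.
\end{multline*}
\end{proposition}

\begin{proof}
For $M=e_i\otimes\nabla\eta$ we have $p(M)=0$. The squared tangential Jacobian is $(1+te_i\cdot\nabla_K\eta)^2+t^2\nu_i^2|\nabla_K\eta|^2$, so $p_K(M)=\frac12\nu_i^2|\nabla_K\eta|^2$. Also $q=\nabla V_i-\sigma_i\nabla\eta$, and the first integrand in \eqref{Q} is
$$|\nabla V_i|^2+\sigma_i^2|\nabla\eta|^2+2\nabla V_i\cdot\big(\partial_i\eta\,\sigma-\sigma_i\nabla\eta-(\nabla\eta\cdot\sigma)e_i\big).$$
Its sum over $i$ is
$$|DV|^2+|\sigma|^2|\nabla\eta|^2-2(\nabla\eta\times\sigma)\cdot\curl V-2(\nabla\eta\cdot\sigma)\dv V.$$
We conclude with $\int|DV|^2=\int(|\dv V|^2+|\curl V|^2)$ and $|\sigma|^2|\nabla\eta|^2=|\nabla\eta\cdot\sigma|^2+|\nabla\eta\times\sigma|^2$.
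\end{proof}

We will apply this in two settings. In the first one, $\X=\R^3$ with the Euclidean metric. In the second one, which serves only for Theorem~\ref{mainannulus}, we assume $0\in K$ and take $\X=\R^3\setminus\{0\}$ with the cylindrical metric $|dx|/|x|$. A \emph{splitting} of $K$ in $\X$ is a partition of $K\cap\X$ into nonempty sets $K_1,K_2$ which are at positive distance for the metric of $\X$. Unless stated otherwise, all the other notions remain Euclidean. We set
$$d_k=d_{K_k},\qquad \delta=d_1+d_2,\qquad O=\{x\in\X: d_K(x)<\delta(x)/4\}.$$
Then $\delta\geq c'$ in the first setting and $\delta\geq c'|x|$ in the second one.

A \emph{corrector} is a pair of smooth maps $\theta:\X\to[0,1]$ and $W:\X\to\R^3$ such that
\begin{gather}
\theta=1\text{ on }\{d_1<\delta/4\},\quad\theta=0\text{ on }\{d_2<\delta/4\},\quad|D^j\theta|\leq C(j)\delta^{-j},\label{theta}\\
\dv W=\nabla\theta\cdot\sigma,\qquad\curl W=\nabla\theta\times\sigma.\label{divcurl}
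\end{gather}
A function $\theta$ as in \eqref{theta} always exists: take a Whitney partition of unity subordinate to balls $B(z,\delta(z)/100)$, and add the functions for which $d_1(z)\leq d_2(z)$. The data $f=(f_0,f_1)=(\nabla\theta\cdot\sigma,\nabla\theta\times\sigma)$ vanish in $O$, so by \eqref{gradient} they are smooth in $\X$, with
\begin{equation}\label{source}
\dv f_1=0,\qquad|D^jf|\leq C(j)\delta^{-3/2-j}.
\end{equation}
In $O$ the field $W$ is harmonic, and $DW$ is symmetric and trace-free.

For a test pair $(Y,\varphi)$ with compact support in $O$, define
$$\Lambda_i(Y,\varphi)=\int\nabla W_i\cdot\Big(\nabla\varphi+\big((\dv Y)I-DY-DY^T\big)\sigma\Big)dx.$$
The \emph{defect} $\DD(B)$ of a ball $B\Subset\X$ of radius $r$ is the supremum of $|\Lambda_i(Y,\varphi)|$ over $i\in\{1,2,3\}$ and over the test pairs with compact support in $B\cap O$ such that $\|\nabla\varphi\|_2\leq1$ and $r\|DY\|_\infty\leq1$. The defect is invariant under the scaling that replaces $\sigma,W,\theta$ by $s^{1/2}\sigma(s\,\cdot)$, $s^{1/2}W(s\,\cdot)$, $\theta(s\,\cdot)$. Adding a constant to $W$ does not change it.

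\begin{proposition}\label{defect}
Let $(\theta,W)$ be a corrector and let $m=(|W|^2+|\sigma|^2)\,dx+\HH^2|_K$. If $\chi\in C_c^\infty(\X)$ equals $1$ on finitely many disjoint balls $B^j$, then
\begin{equation}\label{defectsum}
\sum_j\DD(B^j)^2\leq C\int|\nabla\chi|^2\,dm.
\end{equation}
If $|W|\leq C'|x|^{-1/2}$, then $\DD(B)=0$ for every ball $B\Subset\X$.
\end{proposition}

\begin{proof}
Let $\xi_i=(\chi\theta e_i,\chi W_i)$. By Proposition~\ref{identity} and \eqref{divcurl},
$$\sum_iQ(\xi_i)=\int|\nabla\chi|^2|W-\theta\sigma|^2\,dx+\frac12\int_{K_1}|\nabla_K\chi|^2\,d\HH^2\leq2\int|\nabla\chi|^2\,dm.$$
Fix $i$, let $\zeta_j$ be a test pair as in the definition of $\DD(B^j)$, and set $a_j=\Lambda_i(\zeta_j)$. Since $\chi\theta$ is locally constant on $B^j\cap O$, \eqref{Q} shows that $a_j$ is the value at $(\xi_i,\zeta_j)$ of the bilinear form associated with $Q$. The energy bound gives $Q(\zeta_j)\leq C$. The supports are disjoint, so $Q(\sum a_j\zeta_j)\leq C\sum a_j^2$. By the Cauchy-Schwarz inequality for the nonnegative form $Q$, we get $(\sum a_j^2)^2\leq CQ(\xi_i)\sum a_j^2$, and \eqref{defectsum} follows.

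If $|W|\leq C'|x|^{-1/2}$, then $m(B_R)\leq C'R^2$ for all $R>0$. Take $\chi=h(T^{-1}\log|x|)$, where $h\in C^\infty_c(\R)$ equals $1$ near $0$; when $\X=\R^3$, replace $\chi$ by $1$ in $B_1$. Then $\int|\nabla\chi|^2dm\leq C'/T$, and we let $T\to\infty$.
\end{proof}

We say that a splitting is \emph{neutral} if it has a corrector such that
\begin{gather}
\Lambda_i(Y,0)=0\quad\text{for all $i$ and all }Y\in C_c^\infty(O;\R^3),\label{N1}\\
DW\,\nu=0\quad\text{at every regular point of }K\cap\X.\label{N2}
\end{gather}
This is the case when all the defects vanish. Indeed \eqref{N1} then follows from a partition of unity. For \eqref{N2}, let $A$ be one side of $K$ in a small ball $B$ around a regular point. For $\varphi\in C_c^\infty(B)$, since $W_i$ is harmonic in $B$,
\begin{equation}\label{side}
\Lambda_i(0,\varphi\mathbf 1_A)=\int_A\nabla W_i\cdot\nabla\varphi\,dx=\pm\int_{K}\varphi\,\nabla W_i\cdot\nu\,d\HH^2.
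\end{equation}

\section{Rigidity of neutral splittings}\label{secrigid}

By a \emph{harmonic field} we mean a vector field with zero divergence and zero curl. Its differential is symmetric and trace-free, hence is either zero or of rank at least $2$. It follows that, on a connected open set, the zeros of a harmonic field $F\not\equiv0$ are covered by countably many smooth curves. Indeed $F$ is analytic, so at each zero there is a multi-index $\alpha$ with $\partial^\alpha F=0$ and $D\partial^\alpha F\neq0$, and the implicit function theorem applies to two components of $\partial^\alpha F$.

Notice also that if $\mu=0$ in an open set $U$, then $\sigma$ is a harmonic field in $U$, across $K$. The volume integral in the second identity of \eqref{first} then vanishes when $X$ is supported in $U$. Thus $K$ is \emph{stationary} in $U$, which means that $\int_K\dv_KX\,d\HH^2=0$ for such $X$.

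\begin{proposition}\label{alternative}
Consider a neutral splitting of $K$ in $\X$, and a connected component $Z$ of $\R^3\setminus K$ whose boundary meets both $K_1$ and $K_2$. Then either $\sigma=0$ in $Z$, or $K$ is stationary in a neighborhood of $\overline Z\cap\X$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma^1+\sigma^2$ with $\sigma^1=\theta\sigma-W$ and $\sigma^2=(1-\theta)\sigma+W$. By \eqref{divcurl}, both fields are divergence-free in $\X$, and $\curl\sigma^1=\theta\mu$, $\curl\sigma^2=(1-\theta)\mu$. So $\sigma^k$ is a harmonic field in the component $U_k$ of $\X\setminus K_k$ which contains $Z$. Observe that $\partial Z\cap K_2\subset U_1$ and $\partial Z\cap K_1\subset U_2$.

\medskip

\emph{Step 1. For each $k$, either $\sigma^k$ is constant in $U_k$, or $\mu=0$ in $U_k$.} The field $G=\nabla W_i$ is a harmonic field in $O$, so for $Y\in C_c^\infty(O;\R^3)$,
$$\big((\dv Y)I-DY-DY^T\big)G=\curl(G\times Y)-\nabla(G\cdot Y).$$
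As $\dv\sigma=0$, condition \eqref{N1} says that $\langle\mu,\nabla W_i\times Y\rangle=0$. Near a point of $O$ where $DW\neq0$, two of the vectors $\nabla W_i$ are independent. Every test field supported there is then of the form $\sum_i\nabla W_i\times Y^i$. Hence $\mu=0$ in $O\cap\{DW\neq0\}$.

Take $k=1$, the other case being symmetric, and suppose that $\partial_i\sigma^1\not\equiv0$ in $U_1$ for some $i$. In $U_1$ the support of $\mu$ lies in $K_2$, and $\sigma^1=-W$ near $K_2$. So this support lies in the zero set of the harmonic field $\partial_i\sigma^1$. That set is closed in $U_1$ and covered by countably many curves, so it has zero Newtonian capacity. The test fields which vanish near it are therefore dense, for the $H^1$ norm, among test fields in $U_1$. Since $\mu\in H^{-1}_{\rm loc}$, we get $\mu=0$ in $U_1$.

If $\mu=0$ in both $U_1$ and $U_2$, the proposition is proved. We may thus assume that $\sigma^1$ is constant in $U_1$.

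\medskip

\emph{Step 2. The field $\sigma$ is constant in $Z$.} Suppose not. Then $\sigma^2$ is not constant in $U_2$, so $\mu=0$ in $U_2$. Hence $\sigma$ and $\sigma^1$ are harmonic fields in $U_2$. By analyticity $\sigma^1$ is constant there, so $D\sigma=D\sigma^2$ in $U_2$, and this is $DW$ near $K_1$.

The set $S=K\cap U_2=K_1\cap U_2$ is nonempty and stationary in $U_2$. Near a regular point it is a smooth minimal surface. On this surface $\sigma\cdot\nu=0$ by \eqref{first}, and $D\sigma\,\nu=0$ by \eqref{N2}. Differentiating the first relation along the surface and using the second one, we find that $\sigma$ is in the kernel of the second fundamental form. This form is a trace-free symmetric $2\times2$ matrix, and $\sigma\neq0$ on a dense subset of the surface. So the surface is locally a piece of a plane, with unit normal $e$, say. The harmonic field $\partial_e\sigma=\nabla(\sigma\cdot e)$ vanishes on this piece, hence in $U_2$. Thus
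$$\partial_e\sigma=0\quad\text{and}\quad\sigma\cdot e=0\quad\text{in }U_2.$$
If two independent normals occurred, $D\sigma$ would have rank at most $1$ and would vanish. We may therefore assume that $\nu=\pm e_3$ almost everywhere on $S$.

Stationarity now says that the derivatives of the measure $\HH^2|_S$ in the directions $e_1$ and $e_2$ vanish in $U_2$. So if $\Pi$ is a horizontal plane which meets $S$, then $S\cap\Pi$ is open in $\Pi$. It is also closed in $\Pi\cap\X$, because $\partial U_2\cap\X\subset K_2$. Hence $\Pi\cap\X\subset S$. The function $\sigma\cdot e_1-i\,\sigma\cdot e_2$ is holomorphic on $\Pi\cap\X$. For $y$ in this set, $U_2$ contains the ball of center $y$ and radius $c'\min(1,|y|)$. The mean value property and the energy bound give $|\sigma(y)|\leq C'\max(1,|y|^{-1/2})$. So the possible singularity at $0$ is removable, and $\sigma$ is constant on $\Pi$ by Liouville's theorem. Then $D\sigma$ vanishes on $\Pi\cap\X$, hence in $U_2$, a contradiction.

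\medskip

\emph{Step 3. The constant is zero.} Let $\sigma=a$ in $Z$. Add $\overline Z\cap\partial B_R$ to $K$ and replace $u$ by $0$ in $Z\cap B_R$. This competitor gives, for almost every $R$,
$$|a|^2|Z\cap B_R|\leq\HH^2(Z\cap\partial B_R)=\frac{d}{dR}|Z\cap B_R|.$$
Since $|Z\cap B_R|$ cannot grow exponentially, $a=0$.
\end{proof}

In both cases $Z$ is mean convex in a weak sense. In the stationary case this is the classical maximum principle (see \cite{SW}), whose short proof we recall.

\begin{proposition}\label{barrier}
Let $Z$ be as in Proposition~\ref{alternative} and let $y\in\partial Z\cap\X$. Let $\psi$ be smooth near $y$, with $\psi(y)=0$ and $\nabla\psi(y)\neq0$, and set $n=\nabla\psi/|\nabla\psi|$. If $\{\psi>0\}\subset Z$ near $y$, then $\dv n(y)\leq0$.
\end{proposition}

\begin{proof}
Suppose that $\dv n(y)>0$. After subtracting $|x-y|^4$ from $\psi$, we find a ball $B$ centered at $y$ such that $\dv n\geq c'$ in $\overline B$ and $\psi\leq-|x-y|^4$ in $\overline B\setminus Z$. For small $t>0$ put
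$$G=B\cap\{\psi>-t\},\qquad A=G\setminus Z,\qquad\Gamma=B\cap\{\psi=-t\}\setminus Z.$$
The sets $A$ and $\Gamma$ are relatively compact in $B$, and $\HH^2(K\cap G)>0$ because $y\in K\cap G$. We choose $t$ so that $\HH^2(K\cap\Gamma)=0$.

Assume first that $u$ is constant in $Z$. Let $K'=(K\setminus G)\cup\Gamma$, and let $u'$ be this constant in $Z\cup G$ and $u$ elsewhere. This is a competitor, because $\partial(Z\cup G)\subset K'$ and $K\setminus G\subset K'$. So $\HH^2(K\cap G)\leq\HH^2(\Gamma)$. In particular $\Gamma\not\subset K$, which implies $|A|>0$. But $\partial A\subset(K\cap G)\cup\Gamma$, and the outer normal of $A$ on $\Gamma\setminus K$ is $-n$. The divergence theorem gives the contradiction
$$0<\int_A\dv n\,dx\leq\HH^2(K\cap G)-\HH^2(\Gamma).$$

Assume now that $K$ is stationary in $B$, and let $n^T$ be the part of $n$ tangent to $K$. Since $|n|=1$, we have $\dv_Kn\geq c'-C'|n^T|$. For $X=(\psi+t)_+^2\,n$ we get, on $K\cap G$,
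$$\dv_KX\geq(\psi+t)^2\Big(\frac2t|\nabla\psi||n^T|^2+c'-C'|n^T|\Big),$$
which is positive if $t$ is small. As $X$ vanishes on $K\cap B$ outside a compact subset of $B$, this contradicts stationarity.
\end{proof}

\begin{proposition}\label{rigidity}
There is no neutral splitting of $K$ in $\X$ for which the distance between $K_1$ and $K_2$, in the metric of $\X$, is attained.
\end{proposition}

\begin{proof}
In this proof distances, gradients and Hessians refer to the metric of $\X$. If $\X=\R^3$, let $\LL=\Delta$. Otherwise identify $\X$ with the cylinder $\R\times\mathbb S^2$ through $t=\log|x|$, and let $\LL=\Delta_\X+2\partial_t$. In both cases, at a point where $|\nabla\psi|=1$, the Euclidean quantity $\dv n$ of Proposition~\ref{barrier} is a positive multiple of
\begin{equation}\label{curvature}
\LL\psi-\nabla^2\psi(\nabla\psi,\nabla\psi).
\end{equation}
Suppose that the distance $\lambda>0$ between $K_1$ and $K_2$ is attained. Let $\rho_k$ be the distance to $K_k$, and let $Z$ be the component of $\R^3\setminus K$ which contains the interior of a shortest geodesic from $K_1$ to $K_2$.

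\medskip

\emph{Step 1. We have $\LL\rho_k\leq0$ in $Z\cap\{\rho_k<\lambda\}$.} Since $\LL$ is linear with smooth coefficients, it is enough to check this in the viscosity sense. Let a smooth function $\phi$ touch $\rho_k$ from below at a point $x$ of this set. Let $y\in K_k$ be a nearest point, and let $\gamma$ be a shortest geodesic from $y$ to $x$, with final unit tangent $e$. Since $\rho_k(x)<\lambda$, the geodesic meets $K$ only at $y$, so $\gamma\setminus\{y\}\subset Z$. For $x'\in\gamma$ close to $x$, the function $\rho_k(x')+\dist(x',\cdot)$ is smooth near $x$ and touches $\phi$ from above at $x$. Hence $\nabla\phi(x)=e$ and $\nabla^2\phi(x)(e,e)\leq0$.

There is an isometry $T$ of $\X$ which commutes with $\LL$, slides the complete geodesic containing $\gamma$ along itself, sends $y$ to $x$, and moves no point by more than $\rho_k(x)$. In $\R^3$ it is a translation. In the cylinder it is a translation in $t$, composed with the rotation of $\mathbb S^2$ along the great circle followed by $\gamma$. The function $\psi=\phi\circ T-\rho_k(x)$ satisfies $\psi\leq\rho_k$ near $y$. So in a small ball around $y$, the connected set $\{\psi>0\}$ avoids $K$. It meets $\gamma$, hence it lies in $Z$. Proposition~\ref{barrier} and \eqref{curvature} give $\LL\phi(x)\leq\nabla^2\phi(x)(e,e)\leq0$.

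\medskip

\emph{Step 2. The set $Z$ is a slab.} We have $\rho_1+\rho_2\geq\lambda$, with equality at some point of $Z$. Step 1 applies to both functions near any such point. By the strong minimum principle, $\rho_1+\rho_2=\lambda$ in all of $Z$. So $\LL\rho_1=0$ in $Z$, and $\rho_1$ is smooth there with $|\nabla\rho_1|=1$. Bochner's formula gives
$$0=\tfrac12\LL|\nabla\rho_1|^2=|\nabla^2\rho_1|^2+{\rm Ric}(\nabla\rho_1,\nabla\rho_1).$$
In the cylinder this forces $\nabla\rho_1=\pm\partial_t$, so that $\LL\rho_1=\pm2$, a contradiction. In $\R^3$ it shows that $\rho_1$ is affine in $Z$, say $\rho_1=x_3$. As $\rho_1\in\{0,\lambda\}$ on $\partial Z$, we get $Z=\{0<x_3<\lambda\}$.

\medskip

\emph{Step 3. A slab is not minimal.} Let $\chi\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$. For large $R$, the map $\Phi(x)=x-\lambda\chi(x/R)e_3$ is a diffeomorphism with $|D\Phi-I|\leq C'/R$. With $H=\{x_3\geq\lambda\}$ we have $H\subset\Phi(H)\subset\{x_3\geq0\}$. Consider the competitor
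$$K'=\Phi(K\cap H)\cup(K\cap\{x_3\leq0\}),$$
with $u'=u\circ\Phi^{-1}$ in $\Phi(H)$ and $u'=u$ elsewhere. By the energy bound, the deformation costs at most $C'R$. But the two faces of the slab now coincide on a disk of area $\pi(R^2-\lambda^2)$, which is counted only once. This contradicts minimality for large $R$.
\end{proof}

\section{Counting the necks}\label{secnecks}

Our goal is now to remove the assumption of neutrality when $\X=\R^3$. The following estimate will control the influence of the necks on each other. The point is that the constant does not depend on the number of scales involved.

\begin{proposition}\label{packing}
Let $P\subset K$ be finite and nonempty, and let $B(x,r_x)$, $x\in P$, be disjoint balls. Then
$$\sum_{x\in P}r_x^{3/2}\int_{\R^3}\frac{d_P(y)^{-3/2}}{(r_x+|y-x|)^3}\,dy\leq C\,\#P.$$
\end{proposition}

\begin{proof}
Where $d_P\geq r_x$ we have $d_P\geq\max(d_K,r_x)$. By \eqref{sums}, this region contributes at most $C$ to the term of index $x$.

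For the other region, enumerate $P=\{z_1,z_2,\dots\}$ so that each $z_j$ is as far as possible from $\{z_1,\dots,z_{j-1}\}$. Call $s_j$ this distance, with $s_1=\infty$. The sequence $(s_j)$ is nonincreasing. For every $s>0$, the set $P_s=\{z_j:s_j\geq s\}$ is $s$-separated, and every point of $P$ is within distance $s$ of it. So if $0<d_P(y)<r_x$, there is an index $j$ with
$$|y-z_j|\leq2d_P(y)\leq2\min(s_j,r_x).$$
For this index, $d_P(y)^{-3/2}\leq C|y-z_j|^{-3/2}$ and $r_x+|z_j-x|\leq3(r_x+|y-x|)$. Integrating over the balls $B(z_j,2\min(s_j,r_x))$, we see that the rest of the sum is at most
$$C\sum_{x\in P}\sum_j\frac{r_x^{3/2}\min(s_j,r_x)^{3/2}}{(r_x+|z_j-x|)^3}.$$
For fixed $x$, the terms with $s_j\geq r_x$ add up to at most $C$, by \eqref{sums} applied to $P_{r_x}$. For fixed $j\geq2$ and $l\geq0$, the points $x$ with $2^ls_j<r_x\leq2^{l+1}s_j$ are $2^ls_j$-separated. By \eqref{sums} again, the corresponding terms add up to at most $C2^{-3l/2}$. Summing over $l$ and $j$ finishes the proof.
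\end{proof}

\begin{proposition}\label{nosplit}
The singular set of a global minimizer in $\R^3$ is not the union of two nonempty sets at positive distance from each other.
\end{proposition}

\begin{proof}
Assume that $K=K_1\cup K_2$ is a splitting in $\X=\R^3$. We will produce another global minimizer which contradicts Proposition~\ref{rigidity}.

\medskip

\emph{Step 1. The corrector.} Fix $\theta$ as in \eqref{theta}. Since $\delta\geq\max(d_K,c')$, we deduce from \eqref{source} and \eqref{volume} that $f$ is bounded and that $\int_{B_R}|f|\leq C'R^2$. With $\kappa(x)=x/(4\pi|x|^3)$, set
\begin{equation}\label{BS}
W(x)=\int\Big(f_0(y)\big(\kappa(x-y)-\kappa(-y)\big)+f_1(y)\times\big(\kappa(x-y)-\kappa(-y)\big)\Big)dy.
\end{equation}
The integral converges because the kernel is $O(|y|^{-3})$ at infinity. If $f$ is replaced by $\chi_Rf$, where $\chi_R$ is a standard cut-off at scale $R$, the resulting field has divergence $\chi_Rf_0$ and curl $\chi_Rf_1-\kappa*(\nabla\chi_R\cdot f_1)$. The last term is $O(1/R)$ on compact sets. So $W$ solves \eqref{divcurl}, and it is smooth. A change of origin only adds a constant to $W$.

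\medskip

\emph{Step 2. Definition of the necks.} Fix $L\geq100$. We stress that the constants $C$ do not depend on $L$. A \emph{neck} is a point $x\in K_1$ such that
$$\delta(z)\geq\delta(x)-|z-x|/L\qquad\text{for all }z\in K_1.$$
We attach to it the radius $r_x=L\delta(x)/10$ and the ball $B^x=B(x,r_x)$. Let $P$ be a maximal family of necks whose balls are disjoint. We claim that for all $y\in\R^3$ and $x\in P$,
\begin{equation}\label{neck}
\delta(y)\geq\delta(x)-2|y-x|/L,\qquad d_P(y)\leq3L\delta(y).
\end{equation}
Let $z\in K_1$ be a point nearest to $y$. Then $\delta(z)=d_2(z)\leq\delta(y)$ and $|z-x|\leq2|y-x|$, which gives the first inequality. Next, let $x'$ minimize $\delta+|\cdot-z|/L$ on $K_1$. It is a neck, with $\delta(x')\leq\delta(z)$ and $|x'-z|\leq L\delta(z)$. By maximality there is $x''\in P$ with $|x'-x''|\leq r_{x'}+r_{x''}$. Since $x''$ is a neck, $\delta(x'')\leq\delta(x')+(\delta(x')+\delta(x''))/10$. So $\delta(x'')\leq2\delta(x')$ and $|x'-x''|\leq L\delta(z)$. As $|y-z|\leq\delta(y)$, the second inequality follows.

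For $x\in P$ define
$$\tau(x)=r_x^{3/2}\int_{\R^3}\frac{d_P(y)^{-3/2}}{(r_x+|y-x|)^3}\,dy.$$
Then
\begin{equation}\label{DW}
|DW|\leq C(1+\tau(x))\,\delta(x)^{-3/2}\qquad\text{in }B(x,r_x/2).
\end{equation}
To check this we may assume by scaling that $\delta(x)=1$, so that $r_x=L/10$. By \eqref{neck}, $\delta\geq\max(d_K,1/2)$ in $B^x$. Given $a\in B(x,r_x/2)$, we split $f$ in \eqref{BS} into three parts. The first one is $f$ times a smooth cut-off, equal to $1$ on $B(a,1)$ and supported in $B(a,2)$. It is bounded in $C^1$, so it contributes at most $C$ to $DW(a)$. The other two parts contribute at most the integral of $C|f(y)||y-a|^{-3}$ over $B^x\setminus B(a,1)$ and over $\R^3\setminus B^x$. The first integral is at most $C$ by \eqref{sums}. The second one is at most $C\tau(x)$, because $|f|\leq C(L/d_P)^{3/2}\leq C(r_x/d_P)^{3/2}$.

\medskip

\emph{Step 3. Choice of a good neck.} We claim that there is $x\in P$ with
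\begin{equation}\label{good}
\tau(x)\leq C\qquad\text{and}\qquad\DD(B^x)\leq L^{-2}.
\end{equation}
We may assume that $0\in P$.

If $P$ is finite, \eqref{neck} gives $|f|\leq C'(1+|y|)^{-3/2}$. Then \eqref{BS} converges without the terms $\kappa(-y)$, so after adding a constant we have $|W|\leq C'|x|^{-1/2}$. All the defects vanish by Proposition~\ref{defect}, and Proposition~\ref{packing} provides $x\in P$ with $\tau(x)\leq C$.

Suppose that $P$ is infinite, and let $n(R)=\#(P\cap B_R)$. Since $P$ is $c'$-separated, $n(R)\leq C'R^2$ for $R\geq1$, and $n(R)\to\infty$. By almost maximizing $n(R)/R^3$ on half-lines $[R_0,\infty)$, we find arbitrarily large radii $R$ such that
\begin{equation}\label{doubling}
n(tR)\leq2t^3n\quad\text{for all }t\geq1,\qquad\text{where }n=n(R).
\end{equation}
For $x\in P\cap B_R$ and $R$ large we have $B^x\subset B_{2R}$, because $0\notin B^x$ when $x\neq0$.

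For $0<s\leq\rho$ we have $|\{d_P<s\}\cap B_\rho|\leq C\min(s\rho^2,s^3n(2\rho))$, by \eqref{volume}. The two bounds agree at $s=\rho\,n(2\rho)^{-1/2}$, and a sum over dyadic values of $s$ gives
\begin{equation}\label{moments}
\int_{B_\rho}d_P^{-3/2}\,dy\leq C\rho^{3/2}n(2\rho)^{1/4},\qquad\int_{B_\rho}d_P^{-9/5}\,dy\leq C\rho^{6/5}n(2\rho)^{2/5}.
\end{equation}
The first estimate and \eqref{doubling} yield
\begin{equation}\label{far}
\int_{\R^3\setminus B_{4R}}\frac{d_P^{-3/2}}{|y|^{3}}\,dy\leq C\sum_{l\geq0}(2^lR)^{-3/2}(2^{3l}n)^{1/4}\leq CR^{-3/2}n^{1/4}.
\end{equation}

We first bound the defects. Recall that $|f|\leq C(L/d_P)^{3/2}$. By the Hardy-Littlewood-Sobolev inequality and \eqref{moments}, the part of $W$ that comes from $f\mathbf 1_{B_{4R}}$ is, up to a constant, a field whose squared $L^2$ norm is at most
$$C\|f\mathbf 1_{B_{4R}}\|_{6/5}^2\leq CL^3R^2n^{2/3}.$$
By \eqref{far}, the gradient of the other part is at most $CL^{3/2}R^{-3/2}n^{1/4}$ in $B_{3R}$. So after adding a constant to $W$, we have $\int_{B_{3R}}|W|^2\leq CL^3R^2n^{2/3}$. We apply \eqref{defectsum} with $\chi\in C_c^\infty(B_{3R})$ such that $\chi=1$ on $B_{2R}$ and $|\nabla\chi|\leq C/R$, and obtain
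\begin{equation}\label{sumD}
\sum_{x\in P\cap B_R}\DD(B^x)^2\leq CL^3n^{2/3}.
\end{equation}

We now bound $\tau$. In $B_{4R}$, the function $d_P$ is the distance to the finite set $P\cap B_{9R}$, to which Proposition~\ref{packing} applies. Outside $B_{4R}$ we use \eqref{far}. The balls $B^x$ are disjoint and centered on $K$, so $\sum_{x\in P\cap B_R}r_x^2\leq CR^2$, and H\"older's inequality gives $\sum_{x\in P\cap B_R} r_x^{3/2}\leq CR^{3/2}n^{1/4}$. Altogether,
\begin{equation}\label{sumtau}
\sum_{x\in P\cap B_R}\tau(x)\leq Cn(9R)+Cn^{1/2}\leq Cn.
\end{equation}
By \eqref{sumD}, \eqref{sumtau} and Chebyshev's inequality, one of the $n$ points of $P\cap B_R$ satisfies both $\tau(x)\leq C$ and $\DD(B^x)^2\leq CL^3n^{-1/3}$. Since $n$ can be taken arbitrarily large with $L$ fixed, \eqref{good} follows.

\medskip

\emph{Step 4. Conclusion.} For each integer $L\geq100$ take a neck $x$ as in \eqref{good}, and translate and rescale so that $x=0$ and $\delta(0)=1$. We mark the resulting objects with a superscript $L$. By Proposition~\ref{known}(iii), along a subsequence $(u^L,K^L)$ converges to a global minimizer $(u^\infty,K^\infty)$, and each $K_k^L$ converges to a nonempty closed set $K_k^\infty$. By \eqref{neck}, $\delta^\infty\geq1=\delta^\infty(0)$. So $K^\infty=K_1^\infty\cup K_2^\infty$ is a splitting for which the distance equals $1$ and is attained.

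By \eqref{theta} and \eqref{source}, $\theta^L$ and $f^L$ are locally bounded in every $C^j$. By \eqref{DW} and \eqref{good}, $|DW^L|\leq C$ in $B_{L/20}$. We normalize $W^L(0)=0$. By interior elliptic estimates, a further subsequence of $(\theta^L,W^L)$ converges in $C^\infty_{\rm loc}$ to a corrector $(\theta^\infty,W^\infty)$ of the limit splitting.

Let us check that it is neutral. A field $Y\in C_c^\infty(O^\infty;\R^3)$ is supported in $O^L\cap B_{L/10}$ for large $L$. Then \eqref{good} gives $|\Lambda_i^L(Y,0)|\leq L^{-1}\|DY\|_\infty$, and \eqref{N1} follows in the limit. Next, let $y$ be a regular point of $K^\infty$ with normal $e$, and let $y^L\in K^L$ tend to $y$. Fix $r$ so small that $B(y,2r)\subset O^\infty$ and that $K^\infty$ is a very flat graph in this ball. For large $L$, Proposition~\ref{known}(ii) applies to $K^L$ in $B(y^L,r)$. Let $A^L$ be the component of $B(y^L,c_0r)\setminus K^L$ which contains $y^L+c_0re/2$. Every point of $B(y,c_0r)\setminus K^\infty$ is joined to one of the points $y\pm c_0re/2$ by a path in this set, and the path avoids $K^L$ for large $L$. Hence $\mathbf 1_{A^L}\to\mathbf 1_A$ almost everywhere, where $A$ is one side of $K^\infty$ in $B(y,c_0r)$. For $\varphi\in C_c^\infty(B(y,c_0r/2))$ we get from \eqref{good}
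$$\Lambda^\infty_i(0,\varphi\mathbf 1_A)=\lim_L\Lambda_i^L(0,\varphi\mathbf 1_{A^L})=0.$$
By \eqref{side}, this is \eqref{N2}. So the limit splitting is neutral, which contradicts Proposition~\ref{rigidity}.
\end{proof}

\section{Proof of the main results}\label{secproof}

We will use twice the following elementary fact. If two points of a compact set lie in different connected components, then the set has a partition into two compact sets, each containing one of the points.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{mainglobal}]
We prove the first assertion of Theorem~\ref{main} both for Mumford-Shah minimizers and for global minimizers, with no restriction on $r$ in the second case. Letting $r\to\infty$ then gives Theorem~\ref{mainglobal}.

Suppose that the assertion fails with $C_0=2n$, for every integer $n$. Translate and rescale the corresponding minimizer $(u_n,K_n)$ so that $x_0=0$ and $r=1$. Then $K_n\cap\overline B_n$ is the union of two disjoint compact sets $F_1,F_2$, both of which meet $B_1$. Pick $a\in F_1\cap B_1$, let $x_n$ minimize $d_{F_2}+|\cdot-a|/\sqrt n$ on $F_1$, and set $s_n=d_{F_2}(x_n)$. Then $0<s_n\leq2$, $|x_n|\leq1+2\sqrt n$, and
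\begin{equation}\label{pick}
d_{F_2}(z)\geq s_n-|z-x_n|/\sqrt n\qquad\text{for all }z\in F_1.
\end{equation}
We rescale once more, around $x_n$ and at scale $s_n$. The images of the balls $B_n$ exhaust $\R^3$. In the case of Mumford-Shah minimizers, the total scale $s_nr$ satisfies $s_nr\|g\|_\infty^2\leq1/n$. So Proposition~\ref{known}(iii) gives a global minimizer in the limit. Along a subsequence, the sets $(F_k-x_n)/s_n$ converge to two nonempty sets whose union is its singular set. By \eqref{pick} they are at distance at least $1$, which contradicts Proposition~\ref{nosplit}.

It follows that every point of $K$ has arbitrarily small connected neighborhoods in $K$. So $K$ is locally connected and its components are open in $K$. A compact subset of $\Omega$ can therefore meet only finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainannulus}]
Suppose that the statement fails with $C_1=2n$, for every integer $n\geq2$, and normalize again $x_0=0$ and $r=1$. Then $K_n\cap\{1/n\leq|x|\leq n\}$ is the union of two disjoint compact sets $F_1,F_2$, both of which meet $\{1\leq|x|\leq2\}$. If $y\in F_1$ and $2/n\leq|y|\leq n/2$, the assertion just proved, applied in $B(y,|y|/2)$, gives $d_{F_2}(y)\geq|y|/(2C_0)$. Passing to the limit, we obtain a global minimizer $(u,K)$ with $0\in K$, together with a splitting $K_1\cup K_2$ of $K$ in $\X=\R^3\setminus\{0\}$.

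We may assume that the cylindrical distance between $K_1$ and $K_2$ is attained. Indeed, take a minimizing sequence $(y_j,z_j)\in K_1\times K_2$, dilate by $1/|y_j|$, which is an isometry of $\X$, and use Proposition~\ref{known}(iii) again.

Fix $\theta$ as in \eqref{theta}. Since $\delta\geq c'|x|$, we have $|f|\leq C'|x|^{-3/2}$. The flux of $f_1$ through $\partial B_s$ is $O(s^{1/2})$, so $\dv f_1=0$ also across the origin. Hence
$$W(x)=\int\big(f_0(y)\kappa(x-y)+f_1(y)\times\kappa(x-y)\big)dy$$
defines a corrector, and $|W|\leq C'|x|^{-1/2}$. By Proposition~\ref{defect} all the defects vanish. So the splitting is neutral, which contradicts Proposition~\ref{rigidity}.
\end{proof}

\begin{remark}
The functional \eqref{MS} was used only through Proposition~\ref{known}(iii). The same proofs therefore apply to the reduced almost-minimizers with gauge $h$ of \cite{d}. The condition on $r\|g\|^2_\infty$ is then replaced by the requirement that $h(C_0r)$, respectively $h(C_1r)$, be less than a small universal constant.
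\end{remark}

\begin{thebibliography}{99}

\bibitem{afpArt} L. Ambrosio, N. Fusco and D. Pallara, Partial regularity of free discontinuity sets II, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 24 (1997), 39--62.

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{b} A. Bonnet, On the regularity of edges in image segmentation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 13 (1996), 485--528.

\bibitem{DavidBonnet} A. Bonnet and G. David, Cracktip is a global Mumford-Shah minimizer, \emph{Ast\'erisque} 274 (2001).

\bibitem{d} G. David, \emph{Singular sets of minimizers for the Mumford-Shah functional}, Progress in Mathematics 233, Birkh\"auser, 2005.

\bibitem{dleger} G. David and J.-C. L\'eger, Monotonicity and separation for the Mumford-Shah problem, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 19 (2002), 631--682.

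\bibitem{dea} F. Deangelis, Solution of the Mumford-Shah conjecture, arXiv:2609.26732, 2026.

\bibitem{dgcl} E. De Giorgi, M. Carriero and A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Rational Mech. Anal.} 108 (1989), 195--218.

\bibitem{delF} C. De Lellis and M. Focardi, \emph{The regularity theory for the Mumford-Shah functional on the plane}, arXiv:2308.14660.

\bibitem{DPF} G. De Philippis and A. Figalli, Higher integrability for minimizers of the Mumford-Shah functional, \emph{Arch. Ration. Mech. Anal.} 213 (2014), 491--502.

\bibitem{frankel} T. Frankel, On the fundamental group of a compact minimal submanifold, \emph{Ann. of Math. (2)} 83 (1966), 68--73.

\bibitem{kasue} A. Kasue, Ricci curvature, geodesics and some geometric properties of Riemannian manifolds with boundary, \emph{J. Math. Soc. Japan} 35 (1983), 117--131.

\bibitem{LL} C. Labourie and A. Lemenant, Finite number of traces for Mumford-Shah minimizers in dimension 2, arXiv:2509.24426, 2025.

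\bibitem{lem} A. Lemenant, Regularity of the singular set for Mumford-Shah minimizers in $\R^3$ near a minimal cone, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 10 (2011), 561--609. Theorem numbers refer to arXiv:0806.2994.

\bibitem{lem2} A. Lemenant, A rigidity result for global Mumford-Shah minimizers in dimension three, \emph{J. Math. Pures Appl.} 103 (2015), 1003--1023.

\bibitem{ms} D. Mumford and J. Shah, Optimal approximations by piecewise smooth functions and associated variational problems, \emph{Comm. Pure Appl. Math.} 42 (1989), 577--685.

\bibitem{oai} OpenAI, Interior regularity of planar Mumford-Shah minimizers, preprint, github.com/openai/math, September 2026.

\bibitem{SW} B. Solomon and B. White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, \emph{Indiana Univ. Math. J.} 38 (1989), 683--691.

\end{thebibliography}

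\end{document}
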